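\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{comments}{Comments}

\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Pc}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Needles and displacement convexity on graphs]
{Needle decomposition, displacement convexity\\ and sharp isoperimetry on graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a weighted graph, convexity of the entropy along transports of length two is shown to be equivalent, with the same constant, to two global properties. The first is the Lott--Sturm--Villani displacement convexity along $W_p$-optimal couplings, for any $p\ge1$. The second is a needle decomposition of the measure into discrete Gaussians carried by geodesics. The condition tensorizes, and its scaling limits are $CD(K,\infty)$ spaces. It follows from the local criterion of Rapaport and Samson, and also from non-negative Ollivier sectional curvature.

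In positive curvature we obtain an exact L\'evy--Gromov theorem for vertex neighbourhoods, with the discrete Gaussian measures as model spaces. In non-negative curvature, concentration implies isoperimetry, with no dependence on the degree. For even $n$ the curvature of the hypercube $\{0,1\}^n$ equals $2\log(1+2/n)$. This answers the question of Ollivier and Villani on displacement convexity in the hypercube.
\end{abstract}

\maketitle

Section 1 recalls what is known about displacement convexity on graphs and introduces the curvature condition used here (Definition \ref{def}). It is suggested by Samson's analysis of Schr\"odinger bridges at zero temperature \cite{Sam}, where the second derivative of the entropy is bounded in terms of geodesics of length two.

The results are stated in Section 2. The central one is Theorem \ref{main}. Section 3 contains the proofs. Their main new ingredient is a fixed point argument combined with a maximum principle, which produces needles even though geodesics branch. Three elementary lemmas are deferred to the appendix.

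\tableofcontents

\section{Introduction: entropic curvature at distance two}

A geodesic space with a reference measure $m$ satisfies the condition $CD(K,\infty)$ of Lott, Sturm and Villani \cite{LV,Stu} if any two probability measures of finite entropy and variance are joined by a $W_2$-geodesic along which
\begin{equation}\label{LSV}
H(\nu_t)\le(1-t)H(\nu_0)+tH(\nu_1)-\frac K2\,t(1-t)\,W_2^2(\nu_0,\nu_1).
\end{equation}
Here $H(\nu)=\int\log(d\nu/dm)\,d\nu$, and $W_p$ is the Wasserstein distance of order $p$.

Many sharp consequences of a curvature bound come from \emph{localization}. One splits $m$ into one-dimensional measures, called needles, which keep the curvature bound and on each of which a given function has mean zero. Developed in $\R^n$ by Lov\'asz and Simonovits \cite{LS} among others, the method was extended to manifolds by Klartag \cite{Kla}, who used the rays of a $W_1$-optimal transport. For essentially non-branching spaces of finite dimension it gives the L\'evy--Gromov inequality \cite{CMo}, the local-to-global property \cite{CMi}, and the independence of the exponent $p$ \cite{ACC}.

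On graphs, Bonciocat and Sturm \cite{BS} proposed to read \eqref{LSV} with approximate midpoints. Ollivier and Villani \cite{OV} tried this on the hypercube. They proved a midpoint inequality for the independent coupling, and left open the case of optimal couplings. Yancey \cite{Yan} studied this question further and gave an example showing that the coupling cannot be chosen arbitrarily. Other works modify the problem. Erbar and Maas \cite{EM} change the metric. Gozlan, Roberto, Samson and Tetali \cite{GRST14}, Hillion \cite{Hil} and L\'eonard \cite{Leo} let the mass make a binomial number of steps along geodesics. Samson \cite{Sam} proved convexity inequalities on several graphs along L\'eonard's bridges, whose couplings are $W_1$-optimal, and Rapaport and Samson \cite{RS} extracted a general local criterion. On $\Z$ there is also a midpoint inequality \cite{GRST21}, dual to one of Klartag and Lehec \cite{KL}, and a localization lemma \cite{MM}.

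We know of no earlier localization theorem on graphs with branching geodesics. The isoperimetric inequalities derived so far from discrete curvature \cite{KKRT,Mun,CCZ} come from semigroup arguments and do not identify a model space.

From now on $\X$ is the vertex set of a connected, locally finite graph, $d$ is the graph distance, and $x\sim y$ means $d(x,y)=1$. The measure $m$ gives each vertex a finite positive mass. We write $\Pc(\X)$ for the set of finitely supported probability measures.

Call $\nu_0,\nu_1\in\Pc(\X)$ a \emph{two-step pair} if
\[
d(\supp\nu_0,\supp\nu_1)=W_1(\nu_0,\nu_1)=2 .
\]
A \emph{bridge} for such a pair is a random path $X\sim Z\sim Y$ in which $X$ has law $\nu_0$ and $Y$ has law $\nu_1$. It is automatically a geodesic. Its \emph{Markov version} is the bridge with the same laws of $(X,Z)$ and $(Z,Y)$ in which $X$ and $Y$ are independent given $Z$. For a random vertex $U$, the quantity $H(U)$ is the value of $H$ at the law of $U$.

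\begin{definition}\label{def}
Let $\kappa\in\R$. The space $(\X,d,m)$ satisfies $(E_\kappa)$ if every two-step pair has a bridge with
\[
H(X)+H(Y)-2H(Z)\ge\kappa .
\]
The supremum of such $\kappa$ is the \emph{curvature} of the space.
\end{definition}

This condition involves no Markov generator, and it is unchanged when $m$ is multiplied by a constant. If $Z$ takes its values in a set $C$, then $H(Z)\ge-\log m(C)$. So $(E_\kappa)$ implies
\begin{equation}\label{BM}
H(\nu_0)+H(\nu_1)\ge\kappa-2\log m(C)
\end{equation}
for every two-step pair and every set $C$ that contains all common neighbours of a point of $\supp\nu_0$ and a point of $\supp\nu_1$.

Shannon entropy is denoted by $S$, and $H(U|T)$ is the average of $H$ over the conditional laws of $U$ given $T$. Thus
\begin{equation}\label{chain}
H(U)=H(U|T)-S(T)+S(T|U).
\end{equation}
We use the log-sum inequality in the following form. Suppose an index $\alpha$ is drawn with probability $p_\alpha>0$, and $U=u_\alpha$. If the numbers $c_\alpha>0$ satisfy $\sum_{\alpha:u_\alpha=u}c_\alpha\le m(u)$ for all $u$, then
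\begin{equation}\label{logsum}
H(U)\le\sum_\alpha p_\alpha\log\frac{p_\alpha}{c_\alpha}.
\end{equation}
The inequality is strict if the constraints are strict.

\section{Main results: needles, displacement convexity and isoperimetry}

\subsection{Three equivalent forms of the curvature bound}

A random geodesic $\Gamma=(\Gamma_0,\dots,\Gamma_D)$, of random length $D$, is \emph{$W_p$-optimal} if $(\Gamma_0,\Gamma_D)$ is an optimal coupling of its marginals for the cost $d^p$. A \emph{clock of rate} $t\in[0,1]$ is a sequence $\xi_1,\xi_2,\dots$ of $\{0,1\}$-valued random variables, independent of $\Gamma$, with $\Pb(\xi_k=1)=t$ for all $k$. The $\xi_k$ may depend on each other in any way.

A \emph{$\kappa$-needle} is a measure $w$ carried by a geodesic $(\gamma_0,\dots,\gamma_l)$, $l\ge1$, of the form
\[
w(\gamma_k)=e^{a+bk-\kappa k^2/2},\qquad a,b\in\R .
\]
Given a function $f$, set $F_k(w)=\sum_{j\le k}f(\gamma_j)w(\gamma_j)$. The needle is \emph{balanced} if $F_l(w)=0$ and $F_k(w)\ge0$ for all $k$.

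\begin{theorem}\label{main}
Let $\kappa\in\R$ and $p\in[1,\infty)$. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The space $(\X,d,m)$ satisfies $(E_\kappa)$.
\item Any $\nu_0,\nu_1\in\Pc(\X)$ are joined by a $W_p$-optimal random geodesic $\Gamma$ such that, for every $t\in[0,1]$ and every clock of rate $t$, with $N=\xi_1+\dots+\xi_D$,
\begin{equation}\label{conv}
H(\Gamma_N)\le(1-t)H(\nu_0)+tH(\nu_1)-\frac\kappa2\,\E\big[N(D-N)\big].
\end{equation}
\item For every finitely supported $f:\X\to\R$ with $\int f\,dm=0$, there are finitely many balanced $\kappa$-needles $w_\alpha$ such that
\[
\sum_\alpha w_\alpha\le m,\qquad\text{with equality on }\{f\ne0\},
\]
and a $1$-Lipschitz function $\phi$ that increases by $1$ at each step of each needle.
\end{enumerate}
\end{theorem}

\begin{comments}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The \emph{rounding clock} is defined by $\xi_1+\dots+\xi_k=\lfloor tk+U\rfloor$, with $U$ uniform on $[0,1)$. Given $D$, the integer $N$ is then within distance less than $1$ of its mean $tD$, and its variance is at most $1/4$. For $p=2$ the laws $\nu_t$ of $\Gamma_N$ therefore satisfy
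\begin{equation}\label{round}
\begin{gathered}
W_2^2(\nu_s,\nu_t)\le(t-s)^2\,W_2^2(\nu_0,\nu_1)+\tfrac14,\\
H(\nu_t)\le(1-t)H(\nu_0)+tH(\nu_1)-\frac\kappa2\,t(1-t)\,W_2^2(\nu_0,\nu_1)+\frac{\max(\kappa,0)}8 .
\end{gathered}
\end{equation}
This is \eqref{LSV} up to rounding. At $t=1/2$ it is an analogue, on any graph, of the inequality on $\Z$ of \cite{GRST21}.

\item For independent $\xi_k$, the variable $N$ is binomial and $\E[N(D-N)]=t(1-t)\E[D(D-1)]$. With $p=1$, inequality \eqref{conv} then has the form studied in \cite{Sam,RS}. The geodesic $\Gamma$ need not be a Schr\"odinger bridge, however. We do not claim that $(E_\kappa)$ is equivalent to the definition in \cite{Sam}. The link between the two is Theorem \ref{criteria}(a).

\item The needles in (iii) are transport rays, as in \cite{Kla}. On a balanced needle $w$, the monotone coupling of $f_+w$ and $f_-w$ moves all mass forward, at cost $\sum_kF_k(w)=-\int\phi f\,dw$. Since $\phi$ is $1$-Lipschitz, the sum of these couplings is optimal:
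\begin{equation}\label{rays}
W_1(f_+m,f_-m)=\sum_\alpha\sum_kF_k(w_\alpha).
\end{equation}

\item Property (iii) contains a Lov\'asz--Simonovits lemma. Let $f,g$ be finitely supported, with $\int f\,dm=0<\int g\,dm$. Then $\int f\,dw=0<\int g\,dw$ for some $w$ which is a Dirac mass or a $\kappa$-needle. By Theorem \ref{criteria}, this applies to $\Z^n$ with $\kappa=0$. The needles are then geometric weights on shortest lattice paths.
\end{enumerate}
\end{comments}

\begin{corollary}\label{limit}
Let $\eps_n\to0$, and let $(\X_n,d,\mu_n)$ be finite graphs with probability measures satisfying $(E_{K\eps_n^2})$. Every compact measured Gromov--Hausdorff limit of $(\X_n,\eps_nd,\mu_n)$ satisfies $CD(K,\infty)$.
\end{corollary}

\subsection{Isoperimetric inequalities}

In this part $\X$ is finite and $m=\mu$ is a probability measure. For $A\subset\X$ let $A_r=\{x:d(x,A)\le r\}$, $\partial A=A_1\setminus A$ and $\mu_A=\mu(\cdot\,|A)$. Let $g_{\kappa,s}$ be the probability measure on $\Z$ proportional to $e^{-\kappa(j-s)^2/2}$, and let $\Phi$ be the standard normal distribution function.

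\begin{theorem}\label{LG}
Assume $(E_\kappa)$ with $\kappa>0$, and let $0<\mu(A)<1$. Choose $s\in\R$ such that $\mu(A)=g_{\kappa,s}((-\infty,0])$. Then for every integer $r\ge0$,
\begin{equation}\label{exact}
\mu(A_r)\ge g_{\kappa,s}((-\infty,r]).
\end{equation}
Moreover,
\begin{equation}\label{gauss}
\Phi^{-1}(\mu(A_r))\ge\Phi^{-1}(\mu(A))+r\sqrt\kappa .
\end{equation}
\end{theorem}

\begin{theorem}\label{milman}
Assume $(E_0)$. If $v=\mu(A)\in(0,1/2]$, then
\[
\mu(\partial A)\,W_1(\mu_A,\mu)\ge\frac1{16}\,v\log\frac1v .
\]
In particular, if $W_1(\nu,\mu)\le\sigma\sqrt{2H(\nu)}$ for all $\nu\in\Pc(\X)$, then $\mu(\partial A)\ge\frac1{23\sigma}\,v\sqrt{\log(1/v)}$.
\end{theorem}

\begin{comments}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Inequality \eqref{exact} is optimal for every $\kappa$, every $r$ and every value of $\mu(A)$. Indeed, the restriction of $g_{\kappa,s}$ to any interval satisfies $(E_\kappa)$ (see the comments on Theorem \ref{criteria}), and half-lines approach equality as the interval grows. Inequality \eqref{gauss} has the same form and constant as the theorem of Bakry and Ledoux \cite{BL} for diffusions.

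\item The hypothesis on $\sigma$ is equivalent to a subgaussian bound for Lipschitz functions. Theorem \ref{milman} is thus a discrete version of E.~Milman's theorem \cite{Mil} that concentration implies isoperimetry in non-negative curvature. The use of needles for this purpose follows \cite{Kla}. For related results under Ollivier curvature, see \cite{Mun}. Neither of our two theorems involves the degree or a minimal transition rate.
\end{enumerate}
\end{comments}

\subsection{Product spaces and the discrete hypercube}

A product of graphs carries the sum of the distances and the product of the measures.

\begin{theorem}\label{prod}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item A finite product of spaces satisfying $(E_0)$ satisfies $(E_0)$. If the factors satisfy $(E_{\kappa_i})$ with $\kappa_i>0$, the product satisfies $(E_\kappa)$, where
\[
\frac1{1-e^{-\kappa/2}}=\sum_i\frac1{1-e^{-\kappa_i/2}} .
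\]
\item A product of $n$ finite complete graphs, with any product measure, has curvature at least $2\log(1+2/n)$.
\item On $\{-1,1\}^n$, let $m(x)=\exp\big(\sum_{i<j}b_{ij}x_ix_j+\sum_ih_ix_i\big)$ with $|b_{ij}|\le\beta/n$. The curvature is at least
\[
2\log\Big(1+\frac2n\Big)-\frac{4\beta}n .
\]
Equality holds if $n$ is even, $h=0$ and $b_{ij}=\beta/n$ for all $i<j$.
\end{enumerate}
\end{theorem}

\begin{comments}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The hypercube therefore satisfies \eqref{round}, along a $W_2$-optimal coupling and for all $t$, with $\kappa=2\log(1+2/n)\ge4/(n+1)$. This is the displacement convexity sought in \cite{OV}, where the constant $1/(2n)$ was obtained for the independent coupling, with $t=1/2$ and the cost $W_1^2$. For even $n$, no larger constant is possible in \eqref{conv}.

\item By \eqref{gauss}, every product measure on $n$ finite sets satisfies, for the Hamming distance,
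\[
\Phi^{-1}(\mu(A_r))\ge\Phi^{-1}(\mu(A))+\frac{2r}{\sqrt{n+1}} .
\]

\item For large $n$ the Curie--Weiss model has positive curvature throughout the subcritical range $\beta<1$. The bounds of \cite{RS} reach half of this range. The problem of reaching the critical point is raised there for the curvature of \cite{Sam}.
\end{enumerate}
\end{comments}

\subsection{Local criteria}

Let $L(x,y)>0$, for $x\sim y$, be jump rates with $m(x)L(x,y)=m(y)L(y,x)$. For $d(x,y)=2$ and a common neighbour $z$ of $x$ and $y$, put
\[
L^2(x,y)=\sum_{z':\,x\sim z'\sim y}L(x,z')L(z',y),\qquad r(x,z,y)=\frac{L(x,z)L(z,y)}{L^2(x,y)} .
\]
Following \cite{RS}, set
\[
K_L=\sup_{x,\alpha}\ \sum_{y:\,d(x,y)=2}L^2(x,y)\prod_{z:\,x\sim z\sim y}\Big(\frac{\alpha(z)}{L(x,z)}\Big)^{2r(x,z,y)},
\]
where $\alpha$ ranges over the probability measures on the neighbours of $x$.

\begin{theorem}\label{criteria}\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
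\item The curvature is at least $-2\log K_L$.
\item Let $L$ be a Markov kernel, reversible for $m$, with $L(x,y)>0$ if $x\sim y$ and $L(x,y)=0$ if $d(x,y)\ge2$. Suppose that for all $x\sim z$, the measures $L(x,\cdot)$ and $L(z,\cdot)$ have a coupling carried by pairs at distance at most $1$. Then $(E_0)$ holds.
\end{enumerate}
\end{theorem}

\begin{comments}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item By (a), every upper bound on $K_L$ can be used in the theorems above. On an interval of $\Z$ with the weights $g_{\kappa,s}$, the rates $L(x,y)=\sqrt{m(y)/m(x)}$ give $K_L\le e^{-\kappa/2}$.

\item The hypothesis of (b) is non-negative sectional curvature in the sense of Ollivier; see \cite{CMS,Mun}. So this coupling condition implies displacement convexity, which relates the two approaches compared in \cite{OV}. It holds for the simple random walk on any Cayley graph whose generating set is invariant under conjugation: if $z=xs$, couple $xu$ with $xus$. Examples are all abelian Cayley graphs, and the symmetric group with the transpositions.
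\end{enumerate}
\end{comments}

\section{Proof of the main results}

\subsection{Strategy of proof and general statements}

To build needles, we fix one balanced measure on each relevant geodesic and look for the right mixture of them. The mixture is an equilibrium of a congestion problem, in which paths avoid overloaded vertices. Inequality \eqref{BM} then forces the largest load to occur at an endpoint. A related maximum principle was used by Rajala \cite{Raj} to bound densities in $CD$ spaces.

To prove \eqref{conv}, we split the transport according to the values of the Kantorovich potentials, as in \cite{CMi}. On a graph the pieces overlap at intermediate times. We control the overlap by a suitable choice of the coupling and by Shearer's inequality.

Theorem \ref{LG} follows from a discrete second variation at an extremal set. It is in the spirit of Bavard and Pansu \cite{BP}, and of the use of extremal sets in Pl\"unnecke's inequality \cite{Pet}.

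\subsubsection{The needle decomposition}

\begin{proof}[Proof of Theorem \ref{main}, \textup{(i)$\Rightarrow$(iii)}]
We may assume $f\ne0$. Let $\X_+=\{f>0\}$ and $\X_-=\{f<0\}$, and let $\G$ be the finite set of geodesics from a point of $\X_+$ to a point of $\X_-$. For each $\gamma\in\G$, Lemma \ref{oneD} gives a measure $w_\gamma$ with support $\gamma$. It is a sum of balanced $\kappa$-needles on subpaths of $\gamma$, and at each interior point
\begin{equation}\label{flat}
w_\gamma(\gamma_k)^2\le e^\kappa\,w_\gamma(\gamma_{k-1})\,w_\gamma(\gamma_{k+1}).
\end{equation}
The \emph{load} of a probability measure $P$ on $\G$ is the finitely supported function
\[
\ell_P(z)=\frac1{m(z)}\sum_{\gamma\in\G}P(\gamma)\,w_\gamma(z).
\]
It satisfies $\int f\ell_P\,dm=0$.

\medskip\noindent\textbf{Step 1: an equilibrium.}
Let $M$ be an upper bound for all loads. Take $\eps>0$ such that $\eps M\,d(x,y)<1$ on $\X_+\times\X_-$. Give each edge $\{u,v\}$ the length
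\[
1+\frac\eps2\big(\ell_P(u)+\ell_P(v)\big).
\]
Let $|\gamma|_P$ be the resulting length of a path, and $d_P$ the resulting distance. Then $d\le d_P\le(1+\eps M)d$. On $\X_+\times\X_-$ we have $d_P<d+1$, so the $d_P$-shortest paths between such points belong to $\G$.

To each $(P,\sigma,\tau)\in\Pc(\G)\times\Pc(\X_+)\times\Pc(\X_-)$ associate the set of all $(P',\sigma',\tau')$ such that:
\begin{itemize}
\item the endpoints of $P'$ have laws $\sigma$ and $\tau$, and $\sum_\gamma P'(\gamma)|\gamma|_P$ equals the $W_1$ distance from $\sigma$ to $\tau$ for the metric $d_P$;
\item $\sigma'$ is carried by the minimizers of $\ell_P$ on $\X_+$, and $\tau'$ by its minimizers on $\X_-$.
\end{itemize}
This set is non-empty and convex. The correspondence has a closed graph, because $\ell_P$, $|\gamma|_P$ and the above $W_1$ distance are continuous in $(P,\sigma,\tau)$. By Kakutani's theorem it has a fixed point $(P,\sigma,\tau)$.

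Write $\ell=\ell_P$, $\ell_\pm=\min_{\X_\pm}\ell$ and $\ell^*=\max_\X\ell>0$. Call $\gamma$ \emph{used} if $P(\gamma)>0$. Every used path starts at load $\ell_+$ and ends at load $\ell_-$. By Kantorovich--Rubinstein duality there is a function $\psi$ on $\X$, $1$-Lipschitz for $d_P$, whose increment at each step of a used path equals the length of that edge.

\medskip\noindent\textbf{Step 2: the maximum principle.}
We claim that $\ell^*=\max(\ell_+,\ell_-)$. Suppose that $\ell^*$ is larger. Let $\psi^*$ be the minimum of $\psi$ on $\{\ell=\ell^*\}$, and put
\[
C=\{z:\ \ell(z)=\ell^*,\ \psi(z)=\psi^*\}.
\]
A used path meets $C$ at most once, since $\psi$ increases along it, and never at an endpoint. If a used path $\gamma$ meets $C$, let $z_\gamma$ be the meeting point, $x_\gamma$ the previous vertex and $y_\gamma$ the next one. Draw such a path with probability
\[
q(\gamma)=\frac{P(\gamma)\,w_\gamma(z_\gamma)}{\ell^*\,m(C)} .
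\]
These numbers add up to $1$ because $\ell=\ell^*$ on $C$. Let $\nu_0$ and $\nu_1$ be the laws of $x_\gamma$ and $y_\gamma$.

For all $x\in\supp\nu_0$ and $y\in\supp\nu_1$,
\[
\psi(x)=\psi^*-1-\frac\eps2\big(\ell(x)+\ell^*\big),\qquad
\psi(y)=\psi^*+1+\frac\eps2\big(\ell(y)+\ell^*\big).
\]
By the Lipschitz property, $x$ and $y$ are neither equal nor adjacent. Hence $(\nu_0,\nu_1)$ is a two-step pair. If $z$ is a common neighbour of $x$ and $y$, the Lipschitz property also gives
\[
\psi^*+\frac\eps2\big(\ell^*-\ell(z)\big)\le\psi(z)\le\psi^*-\frac\eps2\big(\ell^*-\ell(z)\big).
\]
Thus $z\in C$, and \eqref{BM} holds for this set $C$.

On the other hand $\ell(y_\gamma)\le\ell^*$, and $\ell(x_\gamma)<\ell^*$ because $\psi(x_\gamma)<\psi^*$. So we may apply \eqref{logsum} to $\nu_1$ with $c_\gamma=P(\gamma)w_\gamma(y_\gamma)/\ell^*$, and its strict form to $\nu_0$ with $c_\gamma=P(\gamma)w_\gamma(x_\gamma)/\ell^*$. Together with \eqref{flat} this gives
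\[
H(\nu_0)+H(\nu_1)<\sum_\gamma q(\gamma)\log\frac{w_\gamma(z_\gamma)^2}{m(C)^2\,w_\gamma(x_\gamma)\,w_\gamma(y_\gamma)}\le\kappa-2\log m(C).
\]
This contradicts \eqref{BM} and proves the claim.

\medskip\noindent\textbf{Step 3: conclusion.}
By the claim, the non-negative function $\ell^*-\ell$ vanishes on one of the sets $\X_+$, $\X_-$. Since $\int f(\ell^*-\ell)\,dm=0$, it vanishes on both.

Now let $\eps\to0$, and let $P$ be a limit point of the equilibria. Its load still attains its maximum $\ell^*>0$ at every point of $\{f\ne0\}$. Since $d_P\to d$, the limit $P$ is $W_1$-optimal for $d$. Duality gives a $1$-Lipschitz function $\phi$ that increases by $1$ at each step of each used path. The needles that make up the measures $P(\gamma)w_\gamma/\ell^*$, for used $\gamma$, satisfy (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, \textup{(iii)$\Rightarrow$(i)}]
Let $(\rho_0m,\rho_1m)$ be a two-step pair, and apply (iii) to $f=\rho_0-\rho_1$. The coupling that gives \eqref{rays} is optimal, so it moves all mass exactly two steps forward along the needles. Therefore, if $w$ is one of the needles and $\rho_0(\gamma_k)>0$, then
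\[
q:=\rho_0(\gamma_k)\,w(\gamma_k)=\rho_1(\gamma_{k+2})\,w(\gamma_{k+2}).
\]
Choosing $(\gamma_k,\gamma_{k+1},\gamma_{k+2})$ with probability $q$, over all needles and all such $k$, defines a bridge. Since $\sum_\alpha w_\alpha\le m$, inequality \eqref{logsum} gives
\[
2H(Z)\le\sum q\log\frac{q^2}{w(\gamma_{k+1})^2}
=\sum q\log\big(e^{-\kappa}\rho_0(\gamma_k)\rho_1(\gamma_{k+2})\big)=H(X)+H(Y)-\kappa.\qedhere
\]
\end{proof}

\subsubsection{Displacement convexity}

\begin{proof}[Proof of Theorem \ref{main}, \textup{(i)$\Leftrightarrow$(ii)}]
For a two-step pair, every $W_p$-optimal geodesic has $D=2$, and the rounding clock of rate $1/2$ gives $N=1$. So (ii) implies (i).

Assume (i). It suffices to treat $p>1$. The case $p=1$ follows by letting $p\downarrow1$, since the law of $\Gamma$ lies in a fixed simplex and \eqref{conv} is a closed condition.

By duality there are functions $u$ on $\supp\nu_0$ and $v$ on $\supp\nu_1$ with $u(x)+v(y)\le d(x,y)^p$, such that a coupling is optimal if and only if it is carried by the pairs where equality holds. Call a geodesic joining such a pair \emph{tight}. Write $X=\Gamma_0$ and $Y=\Gamma_D$.

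\medskip\noindent\textbf{Step 1: choice of $\Gamma$.}
Among the optimal random geodesics from $\nu_0$ to $\nu_1$, take one that maximizes
\begin{equation}\label{select}
S(D|X)+S(D|Y).
\end{equation}
Let $\Lambda=(u(X),v(Y))$, and condition on a value of $\Lambda$. Then $D$ is a constant $l$, and the supports of the conditional laws of $X$ and $Y$ are at distance $l$. Every path of length $l$ between these supports is a tight geodesic. Replace the conditional law of $\Gamma$ by one that minimizes $\sum_kH(\Gamma_k)$ among the random paths of length $l$ with the same two end laws. This leaves \eqref{select} unchanged.

Let $h_k$ be the conditional value of $H(\Gamma_k)$. For $0<k<l$, the conditional laws of $\Gamma_{k-1}$ and $\Gamma_{k+1}$ form a two-step pair. Any bridge for this pair can be glued into the path without changing the laws of the other vertices. Minimality and $(E_\kappa)$ give $h_{k-1}+h_{k+1}-2h_k\ge\kappa$. Hence, for $l\ge1$,
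\begin{equation}\label{piece}
h_k\le\Big(1-\frac kl\Big)h_0+\frac kl\,h_l-\frac\kappa2\,k(l-k),\qquad 0\le k\le l .
\end{equation}

\medskip\noindent\textbf{Step 2: the overlap between the pieces.}
Fix a value of the clock. Then $N$ and $D-N$ are non-decreasing functions of $D$. Put $Z=\Gamma_N$. We claim that
\begin{equation}\label{overlap}
S(D|Z)\le S(D|X,N)+S(D|Y,D-N).
\end{equation}

By monotonicity and Lemma \ref{cross}, any two values of $(N,D-N)$ that are possible given $Z=z$ have a coordinate in common. So, given $Z=z$, one of $N$ and $D-N$ is constant. Therefore
\[
S(D|Z)\le S(D|Z,N)+S(D|Z,D-N).
\]
Let $\Gamma'$ be a copy of $\Gamma$, conditionally independent of it given $(Z,N)$, and let $X'=\Gamma'_0$. Follow $\Gamma'$ for $N$ steps and then follow $\Gamma$. By Lemma \ref{cross} this is a tight geodesic of length $D$ from $X'$ to $Y$, so it competes in \eqref{select}. Thus $S(D|X')\le S(D|X)$. Now $N$ is a function of $D$, and $(X',N)$ has the same law as $(X,N)$. Subtracting $S(N|X')=S(N|X)$, we get
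\[
S(D|X,N)\ge S(D|X',N)\ge S(D|X',Z,N)=S(D|Z,N).
\]
The same argument from the other end gives $S(D|Y,D-N)\ge S(D|Z,D-N)$. This proves \eqref{overlap}.

\medskip\noindent\textbf{Step 3: averaging over the clock.}
For a fixed clock, knowing $N$ is the same as knowing the indicators $\1_{D\ge k}$ for those $k$ with $\xi_k=1$. Each $k$ is selected with probability $t$. Shearer's inequality therefore gives $\E_\xi S(N|X)\ge t\,S(D|X)$, that is, $\E_\xi S(D|X,N)\le(1-t)S(D|X)$. Treating the other term of \eqref{overlap} in the same way, we obtain
\[
\E_\xi S(D|Z)\le(1-t)S(D|X)+t\,S(D|Y).
\]
Since $\E(\xi_1+\dots+\xi_l)=tl$, inequality \eqref{piece} gives
\[
\E_\xi H(Z|\Lambda)\le(1-t)H(X|\Lambda)+tH(Y|\Lambda)-\frac\kappa2\,\E[N(D-N)].
\]
The variable $\Lambda$ determines $D$. Conversely, for $U\in\{X,Y,Z\}$, the pair $(U,D)$ determines $\Lambda$. This follows from $u(X)+v(Y)=D^p$, together with Lemma \ref{cross} when $U=Z$. So \eqref{chain} reads
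\[
H(U)=H(U|\Lambda)-S(\Lambda)+S(D|U).
\]
Adding the two averaged inequalities bounds $\E_\xi H(Z)$ by the right-hand side of \eqref{conv}. Convexity of $H$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
This is the stability argument of \cite{Stu,LV,BS}. Embed all the rescaled spaces in one compact metric space, in which $\mu_n$ converges weakly to the limit measure $\mu$. Let $\nu_0,\nu_1$ have finite entropy with respect to $\mu$. Push them forward by the kernel of an optimal coupling of $\mu$ and $\mu_n$. This gives measures $\nu_i^n\to\nu_i$ whose entropies with respect to $\mu_n$ are no larger.

Apply \eqref{round} to $\nu_0^n,\nu_1^n$ with $t=1/2$. After rescaling, both error terms are $O(\eps_n^2)$. Any limit point of $\nu^n_{1/2}$ is thus a $W_2$-midpoint of $\nu_0$ and $\nu_1$. It satisfies \eqref{LSV} at $t=1/2$, by joint lower semicontinuity of the relative entropy. Dyadic iteration gives the required geodesic.
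\end{proof}

\subsubsection{Isoperimetry}

\begin{proof}[Proof of Theorem \ref{LG}]
Let $(a_j)_{j\in\Z}$ be a positive probability sequence with
\begin{equation}\label{model}
a_{j-1}a_{j+1}\le a_j^2\le e^\kappa a_{j-1}a_{j+1}.
\end{equation}
Let $V:\R\to(0,1)$ be the piecewise linear interpolation of $V(j)=\sum_{i\le j}a_i$. We will show that
\begin{equation}\label{goal}
\mu(A)\ge V(j)\quad\Longrightarrow\quad\mu(A_1)\ge V(j+1).
\end{equation}
Iterating \eqref{goal} with $a=g_{\kappa,s}$ gives \eqref{exact}. For \eqref{gauss}, take $V(j)=\Phi(c+j\sqrt\kappa)$ for $j\in\Z$, with $c=\Phi^{-1}(\mu(A))$. The first inequality of \eqref{model} then holds by log-concavity of the Gaussian measure. The second follows from the Cauchy--Schwarz inequality and the identity $\Phi'(x)^2=e^\kappa\,\Phi'(x-\sqrt\kappa)\,\Phi'(x+\sqrt\kappa)$.

Put $R(t)=1-V(t+1)$ and $G(t)=V(t+1)-V(t)$. The function $G$ interpolates the sequence $(a_{j+1})$ linearly. By \eqref{model} and Cauchy--Schwarz,
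\begin{equation}\label{G}
G(t)^2\le e^\kappa\,G(t-1)\,G(t+1).
\end{equation}
Call a pair $(A,B)$ of non-empty sets \emph{separated} if $d(A,B)\ge2$. As $V/R$ is an increasing bijection from $\R$ to $(0,\infty)$, each separated pair has unique parameters $t\in\R$ and $\theta>0$ with
\[
\theta\mu(A)=V(t),\qquad\theta\mu(B)=R(t).
\]
It suffices to prove that always $\theta\ge1$. Indeed, suppose $\mu(A)\ge V(j)$ and $B=\X\setminus A_1$ is non-empty. Then $\theta\ge1$ gives $t\ge j$ and $\mu(B)\le R(t)\le R(j)$, which is \eqref{goal}.

Take a separated pair $(A,B)$ with the smallest $\theta$ and, subject to this, the largest $t$. Suppose that $\theta<1$. Let $\eta=\theta\mu$ and $C=\X\setminus(A\cup B)$. The graph is connected, so $C\ne\emptyset$. Also $\eta(C)=\theta-V(t)-R(t)<G(t)$. For any separated pair $(A',B')$ and any $\delta>0$,
\begin{align}
\eta(A')=V(t+\delta)\quad&\Longrightarrow\quad\eta(B')<R(t+\delta),\label{e1}\\
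\eta(B')=R(t-\delta)\quad&\Longrightarrow\quad\eta(A')\le V(t-\delta).\label{e2}
\end{align}
To see this, let $t',\theta'$ be the parameters of $(A',B')$. In \eqref{e1}, the equality $\theta'=\theta$ would give $t'=t+\delta>t$. So $\theta'>\theta$, hence $t'>t+\delta$ and $\eta(B')<R(t')<R(t+\delta)$. In \eqref{e2}, $\theta'\ge\theta$ gives $t'\le t-\delta$ and $\eta(A')\le V(t')\le V(t-\delta)$. Both implications are also true when the set in the conclusion is empty.

Let $E\subset C$ be non-empty. Write $\eta(E)=V(t+\delta)-V(t)$ with $0<\delta<1$, and apply \eqref{e1} to $(A\cup E,\,B\setminus E_1)$. This gives
\[
\eta(B\cap E_1)>V(t+1+\delta)-V(t+1)\ge\frac{G(t+1)}{G(t)}\,\eta(E),
\]
where the last step holds because $V'(x+1)/V'(x)$ is non-increasing. Next write $\eta(E)=V(t+1)-V(t+1-\delta)$, with a new $\delta\in(0,1)$, and apply \eqref{e2} to $(A\setminus E_1,\,B\cup E)$. In the same way,
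\[
\eta(A\cap E_1)\ge V(t)-V(t-\delta)\ge\frac{G(t-1)}{G(t)}\,\eta(E).
\]
There are finitely many sets $E$. By \eqref{G}, we can therefore find $\lambda_-,\lambda_+>0$ with $\lambda_-\lambda_+>e^{-\kappa}$ such that
\[
\mu(A\cap E_1)\ge\lambda_-\mu(E),\qquad\mu(B\cap E_1)\ge\lambda_+\mu(E)\qquad\text{for all }E\subset C.
\]
By the weighted form of Hall's theorem, a random vertex of law $\mu_C$ has random neighbours $X\in A$ and $Y\in B$ whose laws are at most $\mu/(\lambda_-\mu(C))$ and $\mu/(\lambda_+\mu(C))$. These laws form a two-step pair, and
\[
H(X)+H(Y)\le-\log(\lambda_-\lambda_+)-2\log\mu(C)<\kappa-2\log\mu(C).
\]
Every common neighbour of a point of $A$ and a point of $B$ lies in $C$. So this contradicts \eqref{BM}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{milman}]
Apply Theorem \ref{main}(iii) with $\kappa=0$ to $f=\1_A-v$. This function has no zero, so $\mu=\sum_\alpha w_\alpha$. Since $f\mu=v(\mu_A-\mu)$, identity \eqref{rays} gives $\sum_\alpha\sum_kF_k(w_\alpha)=v\,W_1(\mu_A,\mu)$. By Cauchy--Schwarz and Lemma \ref{needleiso},
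\[
\mu(\partial A)\cdot v\,W_1(\mu_A,\mu)\ge\bigg(\sum_\alpha\Big[w_\alpha(\partial A)\sum_kF_k(w_\alpha)\Big]^{1/2}\bigg)^2\ge\frac{v^2}{16}\log\frac1v .
\]
The second assertion follows from $H(\mu_A)=\log(1/v)$ and $16\sqrt2<23$.
\end{proof}

\subsection{Application to specific classes of graphs}

\subsubsection{Product spaces}

\begin{proof}[Proof of Theorem \ref{prod}]
Fix a two-step pair in the product. For a bridge, let $I$ and $J$ be the coordinates changed at the first and second steps, and let $T=(I,J)$. Put $\kappa_T=\kappa_i$ if $I=J=i$, and $\kappa_T=0$ if $I\ne J$.

\medskip\noindent\textbf{Step 1: choice of the bridge.}
Take a bridge that maximizes
\[
\Psi=S(T|X)+S(T|Y).
\]
When $I\ne J$ the two moves can be made in either order. As $\Psi$ is concave and invariant under this exchange, we may assume that the order is decided by an independent fair coin.

Condition on the set $\{I,J\}$ and on the values of all the other coordinates. We modify the conditional bridge while keeping its end laws, which does not change $\Psi$.

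If $I=J=i$, the $i$-th coordinates give a two-step pair in the $i$-th factor, and we use the bridge provided by $(E_{\kappa_i})$.

If $\{I,J\}=\{i,j\}$ with $i\ne j$, we use the coupling of $X$ and $Y$ with the largest Shannon entropy subject to $X_i\sim Y_i$ and $X_j\sim Y_j$. We then pick one of the midpoints $Z'=(Y_i,X_j)$ and $Z''=(X_i,Y_j)$ by a fair coin. By maximality, $X$ and $Y$ are independent given $Z'$, and also given $Z''$. Hence
\[
S(X_i|Z')=S(X_i|Z',Y)\le S(X_i|Y),\qquad S(Y_i|Z'')=S(Y_i|Z'',X)\le S(Y_i|X).
\]
By the chain rule,
\[
S(Z')-S(X)+S(Z'')-S(Y)=S(Y_i|X)-S(X_i|Z')+S(X_i|Y)-S(Y_i|Z'')\ge0.
\]
As $m$ is a product measure, this means $H(Z')+H(Z'')\le H(X)+H(Y)$.

The unchanged coordinates are shared by $X$, $Z$ and $Y$. Averaging over them and over $\{I,J\}$ therefore gives $H(X|T)+H(Y|T)-2H(Z|T)\ge\E\kappa_T$. Define $s$ by $2s=S(I|Z)+S(J|Z)$, so that $S(T|Z)\le2s$. By \eqref{chain},
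\begin{equation}\label{p1}
\Delta:=H(X)+H(Y)-2H(Z)\ge\E\kappa_T+\Psi-4s .
\end{equation}
The Markov version of our bridge has the same values of $S(I|X)$, $S(J|Y)$ and $s$. It also satisfies $S(J|X,I)\ge S(J|Z)$ and $S(I|Y,J)\ge S(I|Z)$. Since our bridge maximizes $\Psi$, it follows that
\begin{equation}\label{p2}
\Psi\ge S(I|X)+S(J|Y)+2s .
\end{equation}

\medskip\noindent\textbf{Step 2: proof of (a).}
Eliminating $s$ from \eqref{p1} and \eqref{p2} gives
\[
\Delta\ge\big[\tfrac12\E\kappa_T+2S(I|X)-S(T|X)\big]+\big[\tfrac12\E\kappa_T+2S(J|Y)-S(T|Y)\big].
\]
Given $X=x$, the law $\pi$ of $T$ has two equal marginals $\alpha$. The contribution of $x$ to the first bracket is
\[
\sum_{i,j}\pi_{ij}\log\frac{\pi_{ij}}{\alpha_i\alpha_je^{-\kappa_{(i,j)}/2}}
\ge-\log\Big(1-\sum_i\alpha_i^2\,(1-e^{-\kappa_i/2})\Big).
\]
This is non-negative if all $\kappa_i=0$. If all $\kappa_i>0$, it is at least $\kappa/2$ by Cauchy--Schwarz. The second bracket is treated in the same way.

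\medskip\noindent\textbf{Step 3: proof of (b).}
If the factors are complete, then $I\ne J$. We use a mixture argument of the kind found in Chao and Yu \cite{CY}. Let $I^*$ equal $I$ with probability $\theta$ and $J$ otherwise, according to an independent coin. Then $(X,I^*)$ has the same law as $(X,I)$, so
\[
S(I|X)\ge S(I^*|X,I)=-\theta\log\theta-(1-\theta)\log(1-\theta)+(1-\theta)S(J|X,I).
\]
Optimizing over $\theta$ gives $S(I|X)\ge\log(1+e^{S(J|X,I)})$. Likewise $S(J|Y)\ge\log(1+e^{S(I|Y,J)})$. Inequality \eqref{p2} says that $S(J|X,I)+S(I|Y,J)\ge2s$. The function $\log(1+e^x)$ is convex and increasing, so $S(I|X)+S(J|Y)\ge2\log(1+e^s)$. By \eqref{p1} and \eqref{p2},
\[
\Delta\ge S(I|X)+S(J|Y)-2s\ge2\log(1+e^{-s}).
\]
Given $Z=z$, no index is a possible value of both $I$ and $J$. Otherwise the supports of $X$ and $Y$ would be at distance at most $1$. Hence $s\le\log(n/2)$, which proves (b).

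\medskip\noindent\textbf{Step 4: proof of (c).}
Use the bridge just constructed for the counting measure. Given $(X,Y)$, its two midpoints are equally likely. If $x$ and $y$ differ in the coordinates $i<j$ and have midpoints $z',z''$, then
\[
\log\frac{m(z')\,m(z'')}{m(x)\,m(y)}=-4b_{ij}x_ix_j\ge-\frac{4\beta}n .
\]
So replacing the counting measure by $m$ lowers $\Delta$ by at most $4\beta/n$.

For the equality case, let $C_k=\{x:\sum_ix_i=k\}$. Apply \eqref{BM} to the normalized restrictions of $m$ to $C_{-2}$ and $C_2$. The curvature is then at most
\[
\log\frac{m(C_0)^2}{m(C_{-2})\,m(C_2)}=2\log\Big(1+\frac2n\Big)-\frac{4\beta}n.\qedhere
\]
\end{proof}

\subsubsection{Local criteria}

\begin{proof}[Proof of Theorem \ref{criteria}]
Fix a two-step pair. For adjacent random vertices $U\sim V$, put
\[
\D(U,V)=\sum_{u,v}\Pb(U=u,V=v)\log\frac{\Pb(V=v\,|\,U=u)}{L(u,v)} .
\]
Reversibility gives
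\begin{equation}\label{rev}
H(V)-H(U)=\D(U,V)-\D(V,U).
\end{equation}

(a) Take the bridge of least entropy relative to the measure $m(x)L(x,z)L(z,y)$. This is the Schr\"odinger problem at zero temperature of \cite{Leo,Sam}. By minimality, the bridge equals its Markov version, and the law of $Z$ given $(X,Y)$ is $r(X,\cdot,Y)$. Let $\alpha_x$ and $\pi_x$ be the laws of $Z$ and of $Y$ given $X=x$. These two properties give
\[
\D(X,Z)+\D(Z,Y)=\E\log\frac{\pi_X(Y)}{L^2(X,Y)},\qquad
2\D(X,Z)=\E\log\prod_{z:\,X\sim z\sim Y}\Big(\frac{\alpha_X(z)}{L(X,z)}\Big)^{2r(X,z,Y)}.
\]
Subtract the first identity from the second and apply Jensen's inequality given $X$. This gives $\D(X,Z)-\D(Z,Y)\le\log K_L$. By reversibility the reversed bridge is also minimal, so $\D(Y,Z)-\D(Z,X)\le\log K_L$. Adding these and using \eqref{rev}, we get $2H(Z)-H(X)-H(Y)\le2\log K_L$.

(b) Let $a$ and $b$ be the minima of $\D(X,Z)$ and of $\D(Y,Z)$ over all bridges. Both are attained by Markov bridges. For $x\sim z$, the given coupling defines a kernel $k_{x,z}$ that maps $L(z,\cdot)$ to $L(x,\cdot)$ and moves points by at most one step.

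Let $(X,Z,Y)$ be a Markov bridge, and draw $Z'$ from $k_{X,Z}(Y,\cdot)$. Then $Z'$ is within distance $1$ of both $X$ and $Y$, so $(X,Z',Y)$ is a bridge. Write $\mathrm{KL}$ for the Kullback--Leibler divergence. The Markov property, the data processing inequality and convexity give, in this order,
\begin{align*}
\D(Z,Y)&=\E\,\mathrm{KL}\big(\mathrm{law}(Y|X,Z)\,\big\|\,L(Z,\cdot)\big)\\
&\ge\E\,\mathrm{KL}\big(\mathrm{law}(Z'|X,Z)\,\big\|\,L(X,\cdot)\big)\ge\D(X,Z')\ge a .
\end{align*}
Symmetrically, $\D(Z,X)\ge b$ for every Markov bridge.

By \eqref{rev}, a Markov bridge attaining $a$ satisfies $H(Z)\le H(X)+a-b$. One attaining $b$ satisfies $H(Z)\le H(Y)+b-a$. The equal mixture of these two bridges satisfies $2H(Z)\le H(X)+H(Y)$.
\end{proof}

\section{Appendix: basic lemmas}

\begin{lemma}\label{oneD}
Let $\gamma=(\gamma_0,\dots,\gamma_l)$ be a geodesic with $f(\gamma_0)>0>f(\gamma_l)$. There is a measure $w_\gamma$ with support $\gamma$ that satisfies \eqref{flat} and is a sum of balanced $\kappa$-needles on subpaths of $\gamma$.
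\end{lemma}

\begin{proof}
Put $c_k=f(\gamma_k)e^{-\kappa k^2/2}$. Call $(i,\rho)$ \emph{good} if $\sum_{k=i}^jc_k\rho^k>0$ for all $j\in\{i,\dots,l\}$. The pair $(0,\rho)$ is good for small $\rho>0$.

Let $(i,\rho)$ be good. Since $c_l<0$, there is a smallest $\rho'>\rho$ at which one of these sums vanishes. At $\rho'$ all of them are non-negative. Let $j$ be the last index whose sum is zero; then $j>i$, because $c_i>0$. The weights $(\rho')^ke^{-\kappa k^2/2}$, for $i\le k\le j$, form a balanced needle. If $j<l$, then $(j+1,\rho')$ is good and we repeat.

This cuts $\gamma$ into consecutive blocks with increasing ratios $\rho'$. Let $\rho_k$ be the ratio of the block containing $k$, and set
\[
w_\gamma(\gamma_k)=e^{-\kappa k^2/2}\prod_{j<k}\rho_j .
\]
On each block this is a multiple of the needle found above. Inequality \eqref{flat} holds because $\rho_{k-1}\le\rho_k$.
\end{proof}

\begin{lemma}\label{cross}
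Let $p>1$, and let $\gamma,\gamma'$ be tight geodesics of lengths $i+j$ and $i'+j'$ with $\gamma_i=\gamma'_{i'}$. Then $(i-i')(j-j')\le0$. If $i=i'$, then $u(\gamma_0)=u(\gamma'_0)$, and exchanging the first $i$ steps of $\gamma$ and $\gamma'$ gives tight geodesics. The symmetric statement holds if $j=j'$.
\end{lemma}

\begin{proof}
Let $\gamma$ join $x$ to $y$, and let $\gamma'$ join $x'$ to $y'$. Then
\begin{align*}
(i+j)^p+(i'+j')^p&=u(x)+v(y')+u(x')+v(y)\\
&\le d(x,y')^p+d(x',y)^p\le(i+j')^p+(i'+j)^p .
\end{align*}
By strict convexity this is impossible if $(i-i')(j-j')>0$. If $i=i'$, equality holds throughout. The exchanged paths are then tight geodesics, and $u(x')+v(y)=(i+j)^p=u(x)+v(y)$.
\end{proof}

\begin{lemma}\label{needleiso}
Let $0<v\le1/2$, and let $w$ be a $0$-needle that is balanced for $f=\1_A-v$. Then
\[
w(\partial A)\sum_kF_k(w)\ge\frac{w(\X)^2}{16}\,v^2\log\frac1v .
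\]
\end{lemma}

\begin{proof}
Normalize $w(\X)=1$. Write $w_k=w(\gamma_k)$, $b=w(\partial A)$ and $F=\sum_kF_k$. The sequence $(w_k)$ is geometric. Since $w$ is balanced, $w(A)=v$, $\gamma_0\in A$ and $\gamma_l\notin A$.

Call a maximal interval of indices $k$ with $\gamma_k\notin A$ a \emph{run}. If $R$ is a run with largest weight $b_R$, then
\begin{equation}\label{run}
\sum_{k\in R}F_{k-1}\ge v\sum_{k,j\in R,\ k\le j}w_j\ge\frac v{b_R}\sum_{k,j\in R,\ k\le j}w_kw_j\ge\frac{v\,w(R)^2}{2b_R}.
\end{equation}
Suppose the weights are non-increasing. Then $b_R$ is attained at the first point of $R$, which lies in $\partial A$. Summing \eqref{run} over the runs and using Cauchy--Schwarz gives $bF\ge v(1-v)^2/2\ge v/8$. This is enough, since $v\log(1/v)\le1/e$.

Suppose now that the weights increase. Let $i$ be the first index of the last run, let $Q_k=w_0+\dots+w_k$, and let $q=Q_{i-1}\ge v$. In each earlier run, $b_R$ is attained at the last point, which lies in $\partial A$. So \eqref{run} gives $bF\ge v(q-v)^2/2$. If $q\ge3/4$, this is at least $v/32$, which is again enough.

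Finally let $q\le3/4$. The ratio $w_{k+1}/Q_k$ is non-increasing in $k$, and $w_i\le b$. For $i-1\le k<l$ we thus have $w_{k+1}/Q_k\le b/q$, and also $F_k=v(1-Q_k)$. Hence
\[
bF\ge vq\sum_{k=i-1}^{l-1}\frac{1-Q_k}{Q_k}\,w_{k+1}\ge vq\int_q^1\frac{1-x}x\,dx=vq\Big(\log\frac1q-1+q\Big).
\]
For $q\le3/4$ we have $1-q\le\frac78\log(1/q)$. For $q\in[v,3/4]$, concavity gives $q\log(1/q)\ge\frac12v\log(1/v)$. Therefore $bF\ge\frac1{16}v^2\log(1/v)$.
\end{proof}

\end{document}
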